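\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\Sp{\mathbb S}
\def\p{\partial}\def\ve{\varepsilon}\def\ls{\lesssim}
\def\cT{\mathcal T}\def\cW{\mathcal W}\def\cX{\mathcal X}\def\cP{\mathcal P}\def\fm{\mathfrak m}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Future stability of the radiation universe for the massless Einstein--Vlasov system on $\mathbb T^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Einstein equations on $\T^3$, with zero cosmological constant, coupled to collisionless massless particles. We prove that the flat radiation FLRW solution, and every other expanding Bianchi I solution with matter, is future stable under perturbations without symmetry. The perturbed spacetimes are future causally geodesically complete, their rescaled spatial metrics converge to flat metrics, and the inhomogeneity of the matter decays in time average. The proof combines a Fourier mode decomposition, velocity averaging at the highest order, and commutation vector fields corrected by the gravitational waves. The zero mode is controlled by an auxiliary energy.
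\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem for the massless Einstein--Vlasov system
\begin{equation}\label{EV}
\left\{\begin{aligned}
&\Ric(\mathbf g)_{\mu\nu}=\int_{\R^3}f\,\xi_\mu\xi_\nu\,\frac{d\xi}{|\xi|_{\tilde g}\sqrt{\det\tilde g}},\\
&\p_tf+\p_\xi\Theta\cdot\p_xf-\p_x\Theta\cdot\p_\xi f=0,\qquad \Theta:=\alpha|\xi|_g-X\cdot\xi,
\end{aligned}\right.
\end{equation}
where $x\in\T^3=(\R/2\pi\Z)^3$ and
\[
\mathbf g=a(t)^2\big(-\alpha^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt)\big),\qquad \tilde g=a^2g .
\]
Here $\xi$ is the spatial part of a null covector with $\xi_0=-\Theta$, and $f(t,x,\xi)\ge0$. Initial data $(\tilde g,\tilde k,f)$ are always smooth and satisfy the constraint equations, and $f$ has compact support in $\{\xi\ne0\}$. The sign of the second fundamental form is such that $\tr\tilde k>0$ means expansion.

The Einstein equations see $f$ only through the intensity and its moments,
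\[
I(t,x,\omega):=\int_0^\infty f(t,x,r\omega)r^3dr,\qquad
(\rho,\jmath,S):=\int_{\Sp^2}\Big(|\omega|_g,\ \omega,\ \frac{\omega\otimes\omega}{|\omega|_g}\Big)\frac{I\,d\omega}{\sqrt{\det g}},
\]
where $\Sp^2$ is the Euclidean unit sphere. The radiation FLRW universe is the solution $a=t$, $\alpha=1$, $X=0$, $g_{ij}=\delta_{ij}$, $f=f(|\xi|)$ with $\rho=3$. Its scale factor is proportional to the square root of proper time.

Let $P_{=0}$ be the mean over $\T^3$ with respect to $dx$, and let $P_{\ne0}:={\rm Id}-P_{=0}$.

\begin{definition}\label{gauge}
A solution is \emph{normalized} if $\tilde k=a(\sigma+Hg)$ with $\tr_g\sigma=0$ and $H=H(t)>0$, and
\[
g^{kl}\Gamma^i_{kl}(g)=0,\qquad P_{=0}\sqrt{\det g}=P_{=0}(\alpha\sqrt{\det g})=1,\qquad P_{=0}X=0 .
\]
Data are normalized if they satisfy those of the conditions that do not involve $\alpha,X$. We label the initial time so that $t_0=a(t_0)$.
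\end{definition}

This is a version of the constant mean curvature, spatially harmonic gauge of \cite{AM}. Fix $N=25$, write $\|\cdot\|_k$ for the norm of $H^k(\T^3)$, and set
\begin{gather*}
\gamma:=P_{=0}g,\quad h:=P_{\ne0}g,\quad \Sigma:=P_{=0}\sigma,\quad p:=P_{\ne0}\sigma,\\
E_k(t):=\|h\|_{k+1}+\|\sigma\|_k,\qquad M(t):=\|P_{\ne0}(\rho,\jmath,S)\|_N .
\end{gather*}
Let $\cP$ be the set of positive definite symmetric matrices of determinant one. If $f\not\equiv0$, then by Lemma \ref{hom} the function
\[
\cW_*(\gamma):=2\int_{\Sp^2}|\omega|_\gamma\,P_{=0}I(t_0,\omega)\,d\omega
\]
has a unique minimum point $\gamma_*$ on $\cP$.

Our results are the following two theorems.

\begin{theorem}\label{thm1}
For every $L\ge1$ there are $\ve_0,\kappa_0,C>0$ with the following property. Let $0<\ve\le\ve_0$, and let normalized data satisfy
\begin{equation}\label{data}
\|I\|_{H^N(\T^3\times\Sp^2)}\le L,\quad \int_{\Sp^2}P_{=0}I\,d\omega\ge L^{-1},\quad
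t_0E_N+|\gamma-\gamma_*|\le\ve,\quad t_0\ge\ve^{-100}.
\end{equation}

$(A_1)$ The future development is a normalized solution on $[t_0,\infty)\times\T^3$, and it is future causally geodesically complete. It obeys $tE_4(t)+|\gamma(t)-\gamma_*|\le C\ve$. Along every null geodesic,
\begin{equation}\label{drift}
|\xi(t_2)-\xi(t_1)|\le Ct_1^{-1/2}|\xi(t_1)|,\qquad t_0\le t_1\le t_2 .
\end{equation}

$(A_2)$ There are $\gamma_\infty\in\cP$ and $c_\infty>0$ such that for $t\ge t_0$
\begin{gather}
\|g-\gamma_\infty\|_5+\|\alpha-1\|_5+\|X\|_5+t|\Sigma|+|a'-c_\infty|\le C(t/t_0)^{-\kappa_0},\label{asym}\\
\frac1t\int_t^{2t}M(s)\,ds\le Ct^{-1/20}.\label{mix}
\end{gather}
\end{theorem}

\begin{theorem}\label{thm2}
Consider translation invariant data on $\T^3$ with $\tr\tilde k>0$ and distribution function $\bar f(\xi)\not\equiv0$, for instance radiation FLRW data. Let $K\subset\R^3\setminus\{0\}$ be a compact set containing the support of $\bar f$, and let $\ve>0$ be small. Among data with $f$ supported in $\T^3\times K$, the given data have a $C^\infty$ neighbourhood in which the following holds.

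$(B_1)$ The maximal globally hyperbolic development is future causally geodesically complete.

$(B_2)$ It contains a Cauchy surface whose induced data satisfy \eqref{data}, with $L$ depending only on $\bar f$. To the future of this surface, $(A_1)$ and $(A_2)$ hold, and
\[
\|g(t)-\bar\gamma_*\|_5+\|f(t)-\bar f\|_{L^\infty}\le C\ve .
\]
Here $\bar\gamma_*$ is the minimum point determined by $\bar f$, and $C$ depends only on $\bar f$.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} does not require $I$ to be nearly homogeneous or nearly isotropic. The last condition in \eqref{data} says that the torus is small compared with the Hubble radius.
\end{remark}

\begin{remark}
The limit $\gamma_\infty$ is the unique element of $\cP$ for which the total limiting stress of the particles and of the gravitational waves is isotropic; see \eqref{measure}. The contribution of the waves is Isaacson's effective stress \cite{Is}.
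\end{remark}

\begin{remark}
The decay \eqref{mix} is a time average. We do not prove that $M(t)\to0$ along every sequence of times.
\end{remark}

For Vlasov matter, stability without symmetry is known under accelerated expansion \cite{Ri,JTV}, near the Milne model \cite{AF}, and near Minkowski space (see, e.g., \cite{T1,FJS}). The radiation universe on $\T^3$ has neither fast expansion nor spatial dispersion, and the published results on its nonlinear stability that we know of concern homogeneous perturbations. Heinzle and Uggla \cite{HU} proved isotropization for diagonal Bianchi I solutions. Barzegar, Fajman and Hei\ss el \cite{BFH} obtained decay rates near isotropy and raised the question of stability under less symmetric perturbations. Non-diagonal small data were treated in \cite{LNT}. Taylor \cite{T2} proved stability on $\R^3$ in spherical symmetry. Taylor and Velozo Ruiz \cite{TV} studied phase mixing for the Vlasov equation on fixed toroidal FLRW backgrounds. For other matter models with decelerated expansion we refer to \cite{BFW}. A perfect radiation fluid behaves differently: on this background it can form shocks from small data \cite{Sp}. Theorem \ref{thm2} answers the question of \cite{BFH} with no symmetry assumption.

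Let us describe the proof. Its splitting into zero and non-zero modes follows the work of Hou, Tao and Yin \cite{HTY} on wave equations on $\R^d\times\T$. Here the non-zero Fourier modes are estimated one at a time with a polynomial loss in the frequency. That loss is paid for by a highest order energy which may grow slowly. The zero mode is controlled by an auxiliary energy. In our problem there is no unbounded direction, and all decay of the metric comes from the expansion. The gravitational waves have size $\ve/t$, which is not integrable. Three difficulties result.

First, the equation for $th$ has a source of size $t^{-1}M$. We gain a power of $t$ in time average by a velocity averaging lemma of the type in \cite{GLPS,PS}. It needs no regularity in $\omega$ and loses no derivative in $x$. Second, the waves interact with each other. A normal form \cite{Sh} removes this interaction, because resonant triples are collinear and collinear gravitational waves do not couple, a fact known in wave turbulence \cite{GN}. Third, $\nabla_\omega I$ has size $t$. Commuting the Vlasov equation with $\p_x$ therefore produces a coefficient of size $\ve$, where $\ve/t$ is needed. This is the main difficulty. In the spirit of \cite{FJS}, we correct $\p_x$ by the deflection of light rays. The divisor in this correction vanishes to second order for rays travelling with a wave. So does the coupling, as is familiar from Doppler tracking \cite{EW}. The transverse force vanishes to third order, and hence the correction is uniformly Lipschitz in $\omega$. This is enough to close the estimates.

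\medskip
Notations:
\begin{itemize}
\item $u_n:=P_{=0}(e^{-in\cdot x}u)$. Sums over $n$ run over $\Z^3\setminus\{0\}$. We put $\hat n:=n/|n|$ and $\nu_n:=n/|n|_\gamma$.
\item $\Delta_\gamma:=\gamma^{kl}\p_k\p_l$ and $v:=\gamma^{-1}\omega/|\omega|_\gamma$. The $\gamma$-trace-free part of $A$ is $A^\circ$, and $\langle\cdot,\cdot\rangle$ is the Hermitian product of tensors defined by $\gamma$.
\item $\Pi_n$ is the $\gamma$-orthogonal projection of symmetric matrices onto $\{A:\tr_\gamma A=0,\ A\gamma^{-1}n=0\}$, and $\Pi$ is the corresponding Fourier multiplier.
\item $\Omega:=\omega\times\nabla_\omega$ denotes the three rotation fields of $\Sp^2$. They are divergence free.
\item A prime is $d/dt$. Unless stated otherwise, constants in $\ls$, $\sim$ and $O(\cdot)$ depend only on $L$.
\end{itemize}

\section{Preliminaries and bootstrap assumptions}

\subsection{Some basic lemmas}

We use the standard local theory \cite{CB,Ri,Sv}; the massless case is in \cite{Sv}. Data as above have a unique maximal globally hyperbolic development. On compact regions it depends continuously on the data in $C^\infty$, provided the initial supports of $f$ lie in a fixed compact subset of $\{\xi\neq0\}$.

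\begin{lemma}\label{eqs}
Normalized data have a normalized development for a short time. A normalized solution satisfies $a'=aH$ and
\begin{gather}
(\p_t-\mathcal L_X)g=2\alpha\sigma+2H(\alpha-1)g,\label{eg}\\
(\p_t-\mathcal L_X)\sigma=-\alpha\Ric(g)+\nabla^2\alpha+\alpha a^{-2}S+\zeta g-(\alpha+1)H\sigma+2\alpha\sigma g^{-1}\sigma,\label{es}\\
R(g)=|\sigma|_g^2-6H^2+2a^{-2}\rho,\qquad {\rm div}_g\sigma=-a^{-2}\jmath,\label{con}\\
g^{kl}\p_k\p_l\alpha=\alpha(|\sigma|_g^2+3H^2+a^{-2}\rho)+3H'-3H^2,\label{lapse}\\
g^{kl}\p_k\p_lX^i=2\alpha\sigma^{kl}\Gamma^i_{kl}+(Hg^{ik}-2\sigma^{ik})\p_k\alpha+2\alpha a^{-2}g^{ik}\jmath_k .\label{shift}
\end{gather}
Here $3\zeta=\alpha(|\sigma|_g^2-6H^2+a^{-2}\rho)-\Delta_g\alpha$, and $\Ric(g)=-\frac12g^{kl}\p_k\p_lg+\mathcal Q$, where $\mathcal Q$ is a linear combination of contractions of $g^{-1}\otimes g^{-1}\otimes\p g\otimes\p g$. Moreover,
\begin{equation}\label{eI}
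\cT I=4\beta I,\qquad \cT:=\p_t+V\cdot\p_x+F\cdot\Omega,
\end{equation}
where $V=\p_\xi\Theta$, $F=\p_x\Theta\times\omega$ and $\beta=-\omega\cdot\p_x\Theta$, all evaluated at $\xi=\omega$.
\end{lemma}

\begin{proof}
The linearized mean curvature operator of a slice is $\Delta_{\tilde g}-|\tilde k|^2-a^{-4}\rho$, which is invertible. The implicit function theorem and the maximum principle give a local foliation of constant mean curvature. On each leaf, adding periodic functions to the coordinates makes them harmonic. This fixes them up to a translation, which we choose so that $P_{=0}X=0$. The volume determines $a$, and the condition on $\alpha$ determines the time parameter. The first variation of volume gives $a'=aH$.

Equations \eqref{eg}--\eqref{lapse} are the ADM equations for the metric $a^2g$ and lapse $a\alpha$, with the equation for $\tilde k$ split into its trace and trace-free parts. Applying $\p_t-\mathcal L_X$ to $\Delta_gx^i=0$ gives \eqref{shift}. The formula for $\Ric(g)$ is the usual one in harmonic coordinates. In polar coordinates $\xi=r\omega$ the Vlasov equation is $\cT f+\beta r\p_rf=0$. Integration against $r^3dr$ gives \eqref{eI}.
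\end{proof}

In the next two lemmas $\gamma$ ranges over a compact set of positive definite matrices.

\begin{lemma}\label{TT}
(i) For symmetric $A$, $|A-\Pi_nA|\ls|\tr_\gamma A|+|A\gamma^{-1}\hat n|$.

(ii) If $A=\Pi_nA$, then $\re(A\gamma^{-1}\bar A)=\frac12|A|_\gamma^2(\gamma-\nu_n\otimes\nu_n)$.

(iii) Let $n_1+n_2+n_3=0$ with $n_j\in\Z^3\setminus\{0\}$. If the $n_j$ are collinear and $A_j=\Pi_{n_j}A_j$, then every complete $\gamma$-contraction of $A_1\otimes A_2\otimes A_3$ with copies of the $n_j$ vanishes. If they are not collinear, then for all signs
\[
\big|\pm|n_1|_\gamma\pm|n_2|_\gamma\pm|n_3|_\gamma\big|\gtrsim(\max_j|n_j|)^{-3}.
\]
\end{lemma}

\begin{proof}
Use a $\gamma$-orthonormal coframe containing $\nu_n$. The range of $\Pi_n$ then consists of trace-free symmetric $2\times2$ blocks. This gives (i). The square of a real such block is scalar, which gives (ii). In the collinear case, a quarter turn about the common axis fixes the $n_j$ and changes the sign of each $A_j$. The contraction is invariant, so it equals its negative. In the other case the $n_j$ form a lattice triangle of area $\gtrsim1$. The quantity to be estimated is one of the four factors in Heron's formula, and the other three are $O(\max|n_j|)$.
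\end{proof}

\begin{lemma}\label{avg}
Let $\gamma$ be constant in time. Suppose that $w,G_0,G_1,G_2\in L^2(\R\times\T^3\times\Sp^2)$ satisfy
$(\p_t+v\cdot\p_x)w=G_0+\p_x\cdot G_1+\Omega\cdot G_2$. Then for $0<\lambda\le1$,
\[
\Big\|P_{\ne0}\int_{\Sp^2}w\psi(\omega)\,d\omega\Big\|_{L^2_{t,x}}\ls\|\psi\|_{C^1}\Big(\lambda^{1/2}\|w\|_{L^2}+\lambda^{-2}\sum_j\|G_j\|_{L^2}\Big).
\]
\end{lemma}

\begin{proof}
Take the Fourier transform in $(t,x)$, with dual variables $(s,n)$, $n\ne0$. Let $\chi=\chi_0((s+n\cdot v)/(\lambda|n|))$, where $\chi_0\in C_0^\infty(\R)$ equals one on $[-1,1]$. A slab of width $\lambda$ meets a fixed ellipsoid in area $O(\lambda)$, so the support of $\chi$ in $\omega$ has measure $O(\lambda)$. The Cauchy--Schwarz inequality bounds the contribution of $\chi\hat w$ by the first term. Next,
\[
(1-\chi)\hat w=q(\hat G_0+in\cdot\hat G_1+\Omega\cdot\hat G_2),\qquad q=\frac{1-\chi}{i(s+n\cdot v)},\qquad |q|+|\Omega q|\ls\lambda^{-2}|n|^{-1}.
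\]
Integrate by parts in $\omega$ and use Plancherel's theorem.
\end{proof}

\begin{lemma}\label{moser}
Let $D_1,\dots,D_6$ be divergence free vector fields on $\T^3\times\Sp^2$. Put $\|u\|_{k,D}:=\sum_{|A|\le k}\|D^Au\|_{L^2}$, where $D^A$ runs over words in these fields. If $\sum_i|A_i|\le k$, then
\[
\Big\|\prod_iD^{A_i}u_i\Big\|_{L^2}\le C\sum_i\|u_i\|_{k,D}\prod_{l\ne i}\|u_l\|_{L^\infty},
\]
where $C$ depends only on $k$ and the number of factors.
\end{lemma}

\begin{proof}
For $r\ge2$ and $2/r=1/r_1+1/r_2$, integration by parts gives $\|D_lu\|_{L^r}^2\le(r-1)\|u\|_{L^{r_1}}\|D_l^2u\|_{L^{r_2}}$. We may assume $s=\sum|A_i|\ge1$. The numbers $x_j=\max_{|A|=j}\|D^Au\|_{L^{2s/j}}$ then satisfy $x_j^2\le Cx_{j-1}x_{j+1}$, so $x_j\le Cx_0^{1-j/s}x_s^{j/s}$. The inequalities of H\"older and Young finish the proof.
\end{proof}

Give $\cP$ the Riemannian metric $\langle\cdot,\cdot\rangle$. For a positive measure $\fm$ on $\Sp^2$ put $\cW_\fm(\gamma):=\int|\omega|_\gamma d\fm$. For $\gamma\in\cP$ and symmetric $\Lambda$ with $\tr_\gamma\Lambda=0$, consider
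\begin{equation}\label{ode}
\frac{d\gamma}{d\tau}=2\Lambda,\qquad
\frac{d\Lambda}{d\tau}=-\mathcal H\Lambda+2\Lambda\gamma^{-1}\Lambda+\frac12\Big(\int\frac{\omega\otimes\omega}{|\omega|_\gamma}d\fm\Big)^\circ,\qquad
\mathcal H:=\Big(\frac{|\Lambda|_\gamma^2+\cW_\fm(\gamma)}6\Big)^{1/2}.
\end{equation}
Translation invariant solutions of \eqref{EV} obey \eqref{ode} with $\fm=2I\,d\omega$, $\Lambda=a\Sigma$, $\mathcal H=aH$ and $d\tau=dt/a$. For the diagonal case of the next lemma, compare \cite{HU,BFH}.

\begin{lemma}\label{hom}
Suppose that
\begin{equation}\label{nondeg}
\int(\omega\cdot e)^2d\fm\sim1\quad\text{for all }e\in\Sp^2 .
\end{equation}
Then $\cW_\fm$ has a unique critical point $\gamma_\fm$ on $\cP$. It lies in a fixed compact set, and $\cW_\fm(\gamma)-\cW_\fm(\gamma_\fm)\sim|\gamma-\gamma_\fm|^2$ on compact sets. Solutions of \eqref{ode} satisfy
\begin{equation}\label{lyap}
\frac d{d\tau}\big(|\Lambda|_\gamma^2+\cW_\fm(\gamma)\big)=-2\mathcal H|\Lambda|^2_\gamma
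\end{equation}
and tend to $(\gamma_\fm,0)$ as $\tau\to\infty$. The linearization at this point is exponentially stable, uniformly in $\fm$.
\end{lemma}

\begin{proof}
Taking for $e$ a top eigenvector of $\gamma^{-1}$ gives $\cW_\fm(\gamma)\gtrsim|\gamma^{-1}|^{1/2}$. Hence $\cW_\fm$ is proper on $\cP$, uniformly in $\fm$. Along a geodesic $\gamma_s$ through $\gamma$ we have $|\omega|_{\gamma_s}^2=\sum e^{2sc_i}\omega_i^2$ in a suitable $\gamma$-orthonormal coframe. By the Cauchy--Schwarz inequality,
\[
\frac{d^2}{ds^2}\Big|_{s=0}|\omega|_{\gamma_s}=\frac{2\sum c_i^2\omega_i^2}{|\omega|_\gamma}-\frac{(\sum c_i\omega_i^2)^2}{|\omega|_\gamma^3}\ge\frac{\sum c_i^2\omega_i^2}{|\omega|_\gamma}.
\]
So the Hessian of $\cW_\fm$ is uniformly positive on compact sets. This proves the claims on $\cW_\fm$. In covariant form, \eqref{ode} reads $\nabla_\tau\dot\gamma=-\mathcal H\dot\gamma-2\,{\rm grad}\,\cW_\fm$. This gives \eqref{lyap}, and convergence follows from LaSalle's principle. The linearization is $\ddot y+\mathcal H\dot y+2({\rm Hess}\,\cW_\fm)y=0$ with $\mathcal H\sim1$.
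\end{proof}

Under \eqref{data}, the measure $2P_{=0}I(t_0)\,d\omega$ satisfies \eqref{nondeg}. Indeed, its density is $O(1)$ and its mass is $\gtrsim1$, so a thin band around a great circle carries at most half of the mass.

\subsection{Bootstrap assumptions}

Assume \eqref{data}, and put $\delta=1/200$ and $c_*=(\cW_*(\gamma_*)/6)^{1/2}\sim1$. Until Section 6 we consider a normalized solution on $[t_0,T]$ such that
\begin{equation}\label{boot}
tE_4+|\gamma-\gamma_*|\le\ve_1,\qquad tE_N+\|I\|_{L^2_\omega H^N_x}\le t^\delta,\qquad |aH-c_*|\le c_*/2 .
\end{equation}
Here $\ve_1\ge\ve$ is small and will be fixed in Section 6. Note that $a\sim t$, $H\sim t^{-1}$ and $\|(\rho,\jmath,S)\|_N\ls t^\delta$.

Put $\mu=t^{-1+\delta}$. We write $O_j$ for a quantity whose $H^{N-1}$ norm is $O(\mu^j)$. Define
\[
Q_k:=\ve_1t^{-1}E_k+t^{-2}M,\qquad h_n^\pm:=\Pi_n\Big(\frac12h_n\mp\frac{ip_n}{|n|_\gamma}\Big),\qquad r_n^\pm:=(h_n^\pm)'\mp i|n|_\gamma h_n^\pm .
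\]
Then $\Pi_nh_n=h_n^++h_n^-$ and $\Pi_np_n=\frac i2|n|_\gamma(h_n^+-h_n^-)$. Since $t\ge\ve^{-100}$, we have $Q_N\ls\mu^2\le\ve_1t^{-1}$.

\begin{lemma}\label{basic}
For $k=4$ and $k=N$,
\begin{gather}
\|\alpha-1\|_{k+2}+\|X\|_{k+2}+\|P_{\ne0}(\zeta g)\|_k\ls Q_k,\label{ell}\\
\|h-\Pi h\|_{k+1}+\|p-\Pi p\|_k\ls Q_k,\label{nonTT}\\
\|h^\pm\|_{k+1}\ls E_k,\qquad\|r^\pm\|_k\ls t^{-1}E_k+t^{-2}M.\label{osc}
\end{gather}
The quantities $H'$, $\zeta$, $\tr_\gamma\Sigma$ and $\det\gamma-1$ are $O_2$, and
\begin{equation}\label{exp}
\begin{split}
&\gamma'=2\Sigma+O_3,\qquad\p_th=2p+\mathcal L_X\gamma+O_3,\\
&\p_t\sigma=\tfrac12\Delta_\gamma h+B(h,h)-2H\sigma+2\sigma\gamma^{-1}\sigma+\p^2\alpha+\zeta\gamma+a^{-2}S+O_3 .
\end{split}
\end{equation}
Here $-B(h,h)$ is the quadratic part of $\Ric(g)$, a combination of $\gamma$-contractions of $h\otimes\p^2h$ and $\p h\otimes\p h$.
\end{lemma}

\begin{proof}
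Let $U=|\sigma|_g^2+3H^2+a^{-2}\rho$. By \eqref{lapse},
\[
\Delta_\gamma\alpha=P_{\ne0}\big(U+(\alpha-1)U-(g^{kl}-\gamma^{kl})\p_k\p_l\alpha\big).
\]
The usual tame product estimate gives $\|P_{\ne0}U\|_k\ls Q_k$. The other two terms are $O(\mu\|\alpha-1\|_{k+2})$ in $H^k$. They can be absorbed, because Definition \ref{gauge} gives $|P_{=0}(\alpha-1)|\ls\|P_{\ne0}\alpha\|_0$. The same argument applies to \eqref{shift}. The bound for $\zeta g$ follows from its definition and $\mu^2E_k\le Q_k$.

For \eqref{nonTT} we use Lemma \ref{TT}(i). The equations $\tr_g\sigma=0$ and ${\rm div}_g\sigma=-a^{-2}\jmath$ give $\|\tr_\gamma\sigma\|_k+\|{\rm div}_\gamma p\|_{k-1}\ls Q_k$. The function $R(g)+\frac12\Delta_\gamma\tr_\gamma h$ is at least quadratic and is $O(Q_k)$ in $H^{k-1}$. So the first equation in \eqref{con} gives $\|\tr_\gamma h\|_{k+1}\ls Q_k$. The harmonic condition gives $\|{\rm div}_\gamma h-\frac12d\tr_\gamma h\|_k\ls Q_k$.

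By \eqref{eg}, \eqref{es} and \eqref{ell},
\[
\|\p_th-2p\|_k+\|\p_tp-\tfrac12\Delta_\gamma h\|_{k-1}\ls t^{-1}E_k+Q_k,\qquad|\gamma'|\ls\ve_1t^{-1}.
\]
This implies \eqref{osc}. The remaining claims follow by Taylor expansion of the equations and of $P_{=0}\sqrt{\det g}=1$.
\end{proof}

Finally, define
\[
e_n:=|p_n|_\gamma^2+\tfrac14|n|_\gamma^2|h_n|_\gamma^2,\quad d_n:=|p_n|_\gamma^2-\tfrac14|n|_\gamma^2|h_n|_\gamma^2,\quad b_n:=\re\langle p_n,h_n\rangle,\quad J_n:=\frac{a^2e_n}{|n|_\gamma}.
\]
We call $J_n$ the action of the mode $n$. By \eqref{boot} and \eqref{exp},
\begin{equation}\label{virial}
|b_n|\ls\mu^2|n|^{-N},\qquad b_n'=2d_n+O(\mu^3|n|^{-N}).
\end{equation}

\section{The estimates of the zero mode}

\subsection{The zero mode of the matter}

For functions of $(x,\omega)$ put
\[
[u]_k:=\max_{|A|\le N}\sup_\omega\|(t^{-1}\Omega)^Au(\cdot,\omega)\|_k .
\]
Then $\|u\|_{L^\infty}\ls[u]_2$ and $[uw]_k\ls[u]_2[w]_k+[u]_k[w]_2$. At $\xi=\omega$ write
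\[
\Theta=|\omega|_\gamma+\Theta_1+\Theta_2,\qquad\Theta_1:=-\tfrac12|\omega|_\gamma(\Pi h)(v,v).
\]
For $k=4,N$, Lemma \ref{basic} gives
\begin{equation}\label{coef}
[\Theta_2]_{k+1}\ls Q_k,\qquad[\Omega^{\le1}(V-v,F,\beta)]_k+[\p_xV]_k\ls E_k+t^{-2}M.
\end{equation}
For $k=4$ the last bound is $O(\ve_1t^{-1})$.

We now integrate $\Theta_1$ approximately along straight rays. With $\kappa=1/t$ and $\phi^\pm=\pm1+\nu_n\cdot v$, define
\[
m_n^\pm A:=-\frac{|\omega|_\gamma(\Pi_nA)(v,v)}{2|\hat n|_\gamma(\kappa+i\phi^\pm)},\qquad
\Psi:=\sum_{n,\pm}e^{in\cdot x}|n|^{-1}m_n^\pm h_n^\pm,\qquad G:=\p_x\Psi\times\omega .
\]
The terms $(n,\pm)$ and $(-n,\mp)$ are complex conjugate, so $\Psi$ is real.

\begin{lemma}\label{corr}
Let $\mathcal R:=F-(\p_t+v\cdot\p_x)G$. For $k=4,N$,
\begin{equation}\label{G}
[G]_{k+1}+[\Omega G]_{k+1}\ls E_k,\qquad[\mathcal R]_k\ls t^{-1}E_k+t^{-2}M .
\end{equation}
Moreover, $|\p_x\Psi|\ls t^{-1}$ and $|\cT\p_x\Psi-\p_x\Theta|\ls t^{-3/2}$.
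\end{lemma}

\begin{proof}
Let $z=(\gamma,\omega)$, $d=|\hat n\times\omega|$ and $\varrho=d+\kappa^{1/2}$. The set $\{d=0\}$ does not depend on $\gamma$. The numerator of $m_n^\pm$ is a quadratic form in the component of $v$ that is $\gamma$-orthogonal to $\gamma^{-1}n$. This component is smooth and is $O(d)$. So the $j$th $z$-derivatives of the numerator are $O(\varrho^{2-j})$.

Next, $|\phi^\pm|\ge\frac12(1-(\nu_n\cdot v)^2)\gtrsim d^2$, so $|\kappa+i\phi^\pm|\gtrsim\varrho^2$. The function $\nu_n\cdot v$ takes its extreme values $\pm1$ on $\{d=0\}$. Hence $|\p_z\phi^\pm|\ls d$, and $|\p_z^j\phi^\pm|\ls\varrho^{2-j}$ for $j\ge1$. For $l=0,1$ and $j\le N+1$ we obtain, uniformly in $n$,
\begin{equation}\label{symb}
|\p_z^j(\kappa\p_\kappa)^lm_n^\pm|\ls\varrho^{-j},\qquad
\big|\p_z^j(\kappa\p_\kappa)^l\big((\hat n\times\omega)m_n^\pm\big)\big|\ls\varrho^{1-j}.
\end{equation}
Recall that $\varrho\ge t^{-1/2}$ and $|\gamma'|\ls t^{-1}$. Therefore the symbol $(\hat n\times\omega)m_n^\pm$, its $\Omega$-derivative and its $t\p_t$-derivative are bounded. They remain bounded after up to $N$ applications of $t^{-1}\Omega$. Together with \eqref{osc}, this gives the first bound in \eqref{G}.

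Writing $i\phi^\pm=(\kappa+i\phi^\pm)-\kappa$, we find $(\p_t+v\cdot\p_x)\Psi=\Theta_1-\Xi$, where
\[
\Xi=\sum_{n,\pm}e^{in\cdot x}\Big(\kappa|\hat n|_\gamma m_n^\pm h_n^\pm-|n|^{-1}(\p_tm_n^\pm)h_n^\pm-|n|^{-1}m_n^\pm r_n^\pm\Big).
\]
Thus $\mathcal R=\p_x(\Theta_2+\Xi)\times\omega$, and
\[
[\mathcal R]_k\ls Q_k+\sum_\pm\big(t^{-1}\|h^\pm\|_{k+1}+\|r^\pm\|_k\big).
\]
This is the second bound in \eqref{G}.

The first estimate in \eqref{symb} gives
\[
|\p_x\Psi|+|\p_x^2\Psi|\ls t^{-1},\qquad|\Omega\p_x\Psi|\ls t^{-1/2},\qquad|\p_x\Xi|\ls t^{-3/2}.
\]
Since $|V-v|+|F|\ls t^{-1}$ and $|\p_x\Theta_2|\ls\mu^2$, the last claim follows.
\end{proof}

\begin{lemma}\label{mom}
Estimate \eqref{drift} holds on $[t_0,T]$. For $t_0\le t_1\le t_2\le T$,
\begin{equation}\label{I0}
\Big|\int_{\Sp^2}\psi\,P_{=0}\big(I(t_2)-I(t_1)\big)d\omega\Big|\ls t_1^{-1/2}\|\psi\|_{C^1}.
\end{equation}
\end{lemma}

\begin{proof}
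Along a null geodesic, $\xi'=-|\xi|\p_x\Theta(t,x,\omega)=O(t^{-1}|\xi|)$. Lemma \ref{corr} gives
\[
(\xi+|\xi|\p_x\Psi)'=O(t^{-3/2}|\xi|),
\]
and Gronwall's inequality yields \eqref{drift}. Next,
\[
\int\psi P_{=0}I\,d\omega=(2\pi)^{-3}\iint|\xi|\psi(\xi/|\xi|)f\,dx\,d\xi .
\]
The Hamiltonian flow transports the measure $f\,dx\,d\xi$, and $|\xi|\psi(\xi/|\xi|)$ has Lipschitz constant $O(\|\psi\|_{C^1})$. So \eqref{I0} follows from \eqref{drift} and \eqref{data}.
\end{proof}

\subsection{The zero mode of the metric}

Define
\begin{equation}\label{measure}
\fm_t:=2P_{=0}I\,d\omega+\sum_n|n|J_n\,\delta_{\hat n},\quad
\hat\gamma:=\frac{\gamma}{(\det\gamma)^{1/3}},\quad
\Lambda:=a\Big(\Sigma+\frac34\sum_nb_n\nu_n\otimes\nu_n\Big)^\circ,
\end{equation}
where $\delta_{\hat n}$ is a Dirac mass. By \eqref{boot} and \eqref{I0}, the mass of $\fm_t$ is $O(1)$.

\begin{lemma}\label{zero}
We have $|\hat\gamma-\gamma|+|\Lambda-a\Sigma|\ls t^{-1/2}$ and
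\begin{equation}\label{fried}
6(aH)^2=|\Lambda|^2_{\hat\gamma}+\cW_{\fm_t}(\hat\gamma)+O(t^{-1/2}).
\end{equation}
In the time $\tau=\int_{t_0}^ta^{-1}ds$, the pair $(\hat\gamma,\Lambda)$ solves \eqref{ode} with $\fm=\fm_t$, up to errors $O(t^{-1/2})$.
\end{lemma}

\begin{proof}
The first claim and the equation for $\hat\gamma$ follow from Lemma \ref{basic} and \eqref{virial}. In the formula
\[
\Ric_{ij}=\p_k\Gamma^k_{ij}-\p_j\Gamma^k_{ik}+\Gamma^k_{kl}\Gamma^l_{ij}-\Gamma^k_{jl}\Gamma^l_{ik},
\]
the first two terms have mean zero. In the last two we may linearize $\Gamma$ and replace $h$ by $\Pi h$, with error $O_3$. The third term then vanishes. By Lemma \ref{TT}(ii),
\begin{align*}
P_{=0}\Ric&=\sum_n\Big(-\tfrac14|h_n|_\gamma^2\,n\otimes n+\tfrac12|n|_\gamma^2\re(h_n\gamma^{-1}\bar h_n)\Big)+O_3\\
&=\tfrac14\sum_n|n|_\gamma^2|h_n|_\gamma^2(\gamma-2\nu_n\otimes\nu_n)+O_3 .
\end{align*}
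Consequently
\[
P_{=0}R=\tr_\gamma P_{=0}\Ric+\tfrac12P_{=0}\langle h,\Delta_\gamma h\rangle+O_3=-\tfrac14\sum_n|n|_\gamma^2|h_n|_\gamma^2+O_3 .
\]
The mean of the first constraint is thus $6H^2=|\Sigma|_\gamma^2+\sum e_n+2a^{-2}P_{=0}\rho+O_3$. Since $a^2\mu^3\ls t^{-1/2}$, this proves \eqref{fried}.

Similarly, $2P_{=0}(p\gamma^{-1}p)=\sum|p_n|_\gamma^2(\gamma-\nu_n\otimes\nu_n)+O_3$. Modulo multiples of $\gamma$, the mean of \eqref{es} is therefore
\[
\Sigma'=-2H\Sigma+2\Sigma\gamma^{-1}\Sigma+\sum_n\big(\tfrac12e_n-\tfrac32d_n\big)\nu_n\otimes\nu_n+a^{-2}P_{=0}S+O_3 .
\]
By \eqref{virial}, the correction in $\Lambda$ cancels the terms $d_n$. The trace removed in the definition of $\Lambda/a$ is $O_2$, so it contributes only a multiple of $\gamma$ and an error $O_3$ to $(\Lambda/a)'$. Hence, modulo multiples of $\gamma$,
\[
a\Lambda'=-aH\Lambda+2\Lambda\gamma^{-1}\Lambda+\frac12\int\frac{\omega\otimes\omega}{|\omega|_\gamma}d\fm_t+O(t^{-1/2}).
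\]
Differentiating $\tr_\gamma\Lambda=0$ gives $\tr_\gamma(a\Lambda')=2|\Lambda|_\gamma^2+O(t^{-1/2})$. This determines the multiple of $\gamma$. With \eqref{fried}, we obtain \eqref{ode}.
\end{proof}

\section{The estimates of the non-zero modes}

\subsection{The non-zero modes of the matter}

\begin{lemma}\label{Mlem}
For $t_1\in[t_0,T]$,
\begin{equation}\label{Mint}
\int_{t_1}^{\min(2t_1,T)}M\,dt\ls t_1^{14/15+\delta},\qquad\int_{t_1}^Tt^{-1+\delta}M\,dt\ls t_1^{-1/20}\le\ve^5 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal J=[s,s+s^{2/3}]\cap[t_0,T]$ with $s\in[t_0,T]$, and let $v_s$ be the velocity $v$ at time $s$. Since $|\gamma'|\ls t^{-1}$, on $\mathcal J$ we have
\begin{equation}\label{freeze}
\|g-\gamma(s)\|_N+\sup_\omega\|V-v_s\|_N\ls s^{-1/3}.
\end{equation}
Write \eqref{eI} as
\[
(\p_t+v_s\cdot\p_x)I=(4\beta+\p_x\cdot V+\Omega\cdot F)I-\p_x\cdot\big((V-v_s)I\big)-\Omega\cdot(FI).
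\]
By \eqref{coef} and \eqref{freeze}, each coefficient of $I$ on the right is $O(s^{-1/3})$ in $L^\infty_\omega H^N_x$.

Choose a cutoff $0\le\chi(t)\le1$ supported in $\mathcal J$, with $|\chi'|\ls s^{-1/3}$, such that $\mathcal J\setminus\{\chi=1\}$ has length at most $2s^{1/3}$. Apply Lemma \ref{avg} to $w=\chi(1-\Delta_x)^{N/2}I$. Since $H^N$ is an algebra, \eqref{boot} gives $\|w\|_{L^2}\ls s^{1/3+\delta}$ and $\|G_j\|_{L^2}\ls s^\delta$. With $\lambda=s^{-2/15}$ we get
\[
\Big\|\chi P_{\ne0}\int I\psi\,d\omega\Big\|_{L^2_tH^N_x}\ls s^{1/3-1/15+\delta}\|\psi\|_{C^1}.
\]
By \eqref{freeze}, each component of $(\rho,\jmath,S)$ differs from such a moment by $O(s^{-1/3+\delta})$ in $H^N$. Where $\chi\ne1$ we use $M\ls s^\delta$. The Cauchy--Schwarz inequality now gives $\int_{\mathcal J}M\ls s^{2/3-1/15+\delta}$. Summing over $O(t_1^{1/3})$ such intervals proves the first estimate. A dyadic sum proves the second, because $1/15-2\delta>1/20$.
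\end{proof}

\subsection{The non-zero modes of the metric}

\begin{lemma}\label{act}
For $t_0\le t_1\le t_2\le T$ and $n\ne0$,
\begin{equation}\label{Jn}
|J_n(t_2)-J_n(t_1)|\ls t_1^{-1/20}|n|^{-15}.
\end{equation}
Consequently
\begin{equation}\label{low}
t(\|h\|_5+\|p\|_4)\ls\ve,\qquad\Big|\int\psi\,d(\fm_{t_2}-\fm_{t_1})\Big|\ls t_1^{-1/20}\|\psi\|_{C^1}.
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $\equiv$ means equality up to $O(\mu^4|n|^{-15})$. Put $s_n=\langle\Sigma,\nu_n\otimes\nu_n\rangle$. Then $(\log|n|_\gamma)'=-s_n+O(\mu^3)$.

We differentiate $e_n$ using \eqref{exp}. The terms $2p$ and $\frac12\Delta_\gamma h$ cancel. The terms $\mathcal L_X\gamma$, $\p^2\alpha$ and $\zeta\gamma$ are $O_2$, and their Fourier coefficients are annihilated by $\Pi_n$. By \eqref{nonTT} their contribution is $\equiv0$.

The terms containing $\Sigma$ are computed from Lemma \ref{TT}(ii) and $\tr_\gamma\Sigma=O_2$. The term $2\sigma\gamma^{-1}\sigma$ contributes $-4s_n|p_n|_\gamma^2$. The variation of the tensor norms contributes $2s_ne_n$. The variation of $|n|_\gamma^2$ contributes $-\frac12s_n|n|_\gamma^2|h_n|_\gamma^2$. The sum of these is $-2s_n|p_n|^2_\gamma$. Since $2|p_n|_\gamma^2=e_n+d_n$, we obtain
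\[
e_n'\equiv-(2H+s_n)(e_n+d_n)+\mathcal C_n+2a^{-2}\re\langle S_n,p_n\rangle,
\]
where
\[
\mathcal C_n:=2\re\big\langle\big(B(\Pi h,\Pi h)+2(\Pi p)\gamma^{-1}(\Pi p)\big)_n,\Pi_np_n\big\rangle .
\]
The weight $a^2/|n|_\gamma$ has logarithmic derivative $2H+s_n+O(\mu^3)$. By \eqref{virial},
\begin{equation}\label{Jprime}
a^{-2}|n|_\gamma J_n'\equiv-\tfrac12(2H+s_n)b_n'+\mathcal C_n+2a^{-2}\re\langle S_n,p_n\rangle .
\end{equation}

Multiply by $a^2/|n|_\gamma$ and integrate over $[t_1,t_2]$. The error contributes $O(t_1^{-1+4\delta}|n|^{-15})$. So does the first term after an integration by parts, because $(2H+s_n)'=O(\mu^2)$. The last term contributes $O(|n|^{-2N}\int_{t_1}^Tt^{-1+\delta}M\,dt)$, which is bounded by \eqref{Mint}.

It remains to treat $\mathcal C_n$. It is the real part of a sum of trilinear terms
\[
\mathcal K=c(\gamma,n_1,n_2,n_3)\big[h_{n_1}^{\iota_1},h_{n_2}^{\iota_2},h_{n_3}^{\iota_3}\big],\qquad n_1+n_2=n=-n_3,\quad\iota_j=\pm .
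\]
With $\ell=\max|n_j|$, the coefficients obey $|c|+|\p_\gamma c|\ls\ell^3$. By Lemma \ref{TT}(iii), the collinear terms vanish. For the others, $\Phi=\sum\iota_j|n_j|_\gamma$ satisfies $|\Phi|^{-1}\ls\ell^3$ and $|\Phi'|\ls\ell t^{-1}$. By \eqref{osc}, $|h^\pm_{n_j}|\ls\mu|n_j|^{-N}$ and $|r^\pm_{n_j}|\ls\mu^2|n_j|^{-N}$. Hence
\[
\frac{a^2\mathcal K}{|n|_\gamma}=\Big(\frac{a^2\mathcal K}{i\Phi|n|_\gamma}\Big)'+O\Big(t^2\mu^4\ell^{10}\prod_j|n_j|^{-N}\Big),
\]
and the differentiated quantity is $O(t^2\mu^3\ell^{6}\prod|n_j|^{-N})$. Since $\ell\le2|n||n_1|$ and $N=25$, we have $\sum_{n_1}\ell^{10}\prod|n_j|^{-N}\ls|n|^{-15}$. This proves \eqref{Jn}.

Finally, $t^2(\|h\|_5^2+\|p\|_4^2)\sim\sum|n|^9J_n\ls\ve^2+\ve^5$. The bound for $\fm_t$ follows from \eqref{I0} and \eqref{Jn}.
\end{proof}

\section{Energy estimates}

\subsection{Energy estimates for the metric}

\begin{lemma}\label{aux}
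On $[t_0,T]$ we have $t|\Sigma|+|\gamma-\gamma_*|+|aH-c_*|\ls\ve$.
\end{lemma}

\begin{proof}
Freeze the measure at the final time and define the auxiliary energy
\[
\cX(t):=|\Lambda|_{\hat\gamma}^2+\cW_{\fm_T}(\hat\gamma).
\]
By Lemma \ref{zero} and \eqref{low}, $(\hat\gamma,\Lambda)$ solves \eqref{ode} with $\fm=\fm_T$ up to errors $O(t^{-1/20})$. Thus \eqref{lyap} gives $\cX'\le Ct^{-1-1/20}$, and so $\cX(t)\le\cX(t_0)+C\ve^5$.

By \eqref{data} and \eqref{low}, $\cW_{\fm_T}=\cW_*+O(\ve^2)$ near $\gamma_*$. Lemma \ref{hom}, applied to $\cW_*$, first gives $\cX(t_0)\le\cW_*(\gamma_*)+C\ve^2$. It then gives
\[
|\Lambda|^2+|\hat\gamma-\gamma_*|^2\ls\ve^2,\qquad\cX(t)=\cW_*(\gamma_*)+O(\ve^2).
\]
The claim follows from Lemma \ref{zero}.
\end{proof}

\begin{lemma}\label{top}
On $[t_0,T]$ we have $tE_N\ls\ve_1t^{C\ve_1}$.
\end{lemma}

\begin{proof}
For $1\le|A|\le N$ let $w=\p_x^Ah$ and $q=\p_x^A\sigma$. From \eqref{eg} and \eqref{es},
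\[
(\p_t-X\cdot\p_x)w=2\alpha q+R_1,\qquad(\p_t-X\cdot\p_x)q=\tfrac12\alpha g^{kl}\p_k\p_lw-2Hq+R_2 .
\]
We claim that $\|R_1\|_1+\|R_2\|_0\ls Q_N$. The terms containing $\alpha-1$, $X$ or $\zeta$ are bounded by \eqref{ell}. Since $|A|\ge1$, the term $a^{-2}\p_x^AS$ is $O(t^{-2}M)$ in $L^2$. The remaining terms are $[\p_x^A,g^{kl}]\p_k\p_lh$, $\p_x^A\mathcal Q$ and $\p_x^A(\sigma g^{-1}\sigma)$. They are $O(E_4E_N)$ by the tame product and commutator estimates.

Using Euclidean products of components, put
\[
\mathcal E:=\sum_{1\le|A|\le N}\int_{\T^3}\Big(|q|^2+\tfrac14g^{kl}\p_kw\cdot\p_lw+Hq\cdot w\Big)dx .
\]
Then $\mathcal E\sim\|h\|_{N+1}^2+\|p\|_N^2$. The quantities $\p_tg$, $\p_xg$, $\alpha-1$, $\p_x\alpha$, $X$, $\p_xX$, $H'$ and $H^2$ are all $O(\ve_1t^{-1})$ pointwise. We differentiate $\mathcal E$ and integrate by parts. Up to $O(Q_NE_N)$, the first two terms give $-4H\int|q|^2$, and the third gives $H\int(2|q|^2-\frac12g^{kl}\p_kw\cdot\p_lw)$. Therefore
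\[
\mathcal E'+2H\mathcal E\ls Q_NE_N .
\]
Let $y=(\ve_1^2+a^2\mathcal E)^{1/2}$. Then $tE_N\ls y$ and $y'\ls\ve_1t^{-1}y+t^{-1}M$. Apply \eqref{Mint} and Gronwall's inequality.
\end{proof}

\subsection{Energy estimates for the matter}

Put $\theta=\ve_1^{1/2}$ and $Y=\theta t^{-1}\Omega$. We use the two families of six vector fields
\[
D:=(\p_x,Y),\qquad Z:=(Z_1,Z_2,Z_3,Y),\qquad Z_i:=\p_i+\p_iG\cdot\Omega=\p_i+c_i\cdot Y,
\]
where $c_i=\theta^{-1}t\,\p_iG$. The fields $D$ are divergence free, and $\|u\|_{k,D}\ls[u]_k$ for $k\le N$.

\begin{lemma}\label{vlasov}
On $[t_0,T]$ we have $\|I\|_{N,D}\ls t^{C\theta}$.
\end{lemma}

\begin{proof}
\emph{i) The commutators.} Using $[\Omega_k,\Omega_l]=-\epsilon_{klj}\Omega_j$, we compute
\begin{align*}
[\cT,Z_i]&=-(Z_iV)\cdot\p_x+\theta^{-1}t\,U_i\cdot Y,\\
[\cT,Y_l]&=-t^{-1}Y_l-\theta t^{-1}(\Omega_lV)\cdot\p_x-(\Omega_lF)\cdot Y-\epsilon_{klj}F_kY_j,
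\end{align*}
where $U_i=\cT\p_iG-Z_iF-F\times\p_iG$. The term $\p_iF$ cancels in $U_i$, which leaves
\[
U_i=-\p_i\mathcal R+(V-v)\cdot\p_x\p_iG+(F\cdot\Omega)\p_iG-(\p_iG\cdot\Omega)F-F\times\p_iG .
\]
By \eqref{coef} and \eqref{G}, $[U_i]_{k-1}\ls t^{-1}E_k+t^{-2}M$ for $k=4,N$. The bound on $\Omega G$ is needed for the third term.

Thus, apart from the damping term $-t^{-1}Y_l$, each commutator has the form $\mathcal A\cdot D$ with
\[
[\mathcal A]_{k-1}\ls\theta t^{-1}+\theta^{-1}(E_k+t^{-1}M),\qquad k=4,N.
\]
Put $\lambda(t)=\theta t^{-1}+\theta^{-1}t^{-1}M$. By \eqref{boot}, \eqref{coef}, \eqref{G} and Lemma \ref{top},
\begin{equation}\label{Abd}
[\mathcal A]_3+[\beta]_4\ls\lambda,\quad[\mathcal A]_{N-1}+[\beta]_N\ls t^{C\ve_1}\lambda,\quad\|c\|_{L^\infty}\ls\theta,\quad[c]_N\ls\theta t^{C\ve_1}.
\end{equation}
By \eqref{Mint}, $\int_{t_0}^t\lambda\le\theta\log t+C$.

\emph{ii) The Lipschitz bound.} Since $c$ is small, $|ZI|\sim|DI|$. By \eqref{eI} and \eqref{Abd}, and because the damping term has the good sign,
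\[
\cT(I^2+|ZI|^2)\le C\lambda(I^2+|ZI|^2).
\]
Hence $\|I\|_{L^\infty}+\|DI\|_{L^\infty}\ls t^{C\theta}$.

\emph{iii) The highest order.} Let $|A|\le N$. The difference $Z^AI-D^AI$ is a sum of products of $D$-derivatives of $DI$ and of at least one factor $c$. The total number of these derivatives is at most $N-1$. Lemma \ref{moser} and step ii) give
\begin{equation}\label{equiv}
\|Z^AI-D^AI\|_{L^2}\ls\theta\|I\|_{N,D}+t^{C\theta}.
\end{equation}
Let $j_A$ be the number of fields $Y$ in the word $Z^A$. Then
\[
\cT Z^AI+j_At^{-1}Z^AI=4Z^A(\beta I)+\sum Z^{A'}(\mathcal A\cdot DZ^{A''}I),\qquad|A'|+|A''|=|A|-1 .
\]
Expand each $Z$ on the right in terms of $D$. The first term becomes a sum of products of derivatives of $\beta$, $I$ and factors $c$, of total order at most $N$. The second becomes a sum of products of derivatives of $\mathcal A$, $DI$ and factors $c$, of total order at most $N-1$. By Lemma \ref{moser}, \eqref{Abd} and step ii), the right side is $O(\lambda(\|I\|_{N,D}+t^{C\theta}))$ in $L^2$.

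The divergence $\p_x\cdot V+\Omega\cdot F$ is $O(\lambda)$. Let $y^2=\sum_{|A|\le N}\|Z^AI\|_{L^2}^2+t^{2C\theta}$, with $C$ as in the preceding bounds. By \eqref{equiv}, $y\sim\|I\|_{N,D}+t^{C\theta}$. The $L^2$ estimate for $\cT$ gives $y'\ls\lambda y$, and \eqref{data} gives $y(t_0)\ls t_0^{C\theta}$. Gronwall's inequality proves the lemma, with a larger $C$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem \ref{thm1}}

\begin{proof}[Proof of $(A_1)$]
By Lemmas \ref{act}, \ref{aux}, \ref{top} and \ref{vlasov}, there is $C_1=C_1(L)\ge1$ such that \eqref{boot} implies
\[
tE_4+|\gamma-\gamma_*|+|aH-c_*|\le C_1\ve,\qquad tE_N+\|I\|_{L^2_\omega H^N_x}\le C_1t^{C_1\sqrt{\ve_1}} .
\]
Take $\ve_1=2C_1\ve$. Choose $\ve_0$ so small that, in addition to the earlier smallness conditions, $C_1\sqrt{\ve_1}\le\delta/2$, $C_1\ve\le c_*/4$ and $t_0^{\delta/2}\ge\ve^{-1/4}\ge2C_1$. Then every inequality in \eqref{boot} is improved by a factor $1/2$.

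These inequalities hold strictly at $t_0$ when $\ve_0$ is small. For the first two this follows from \eqref{data}. For the third, the mean of \eqref{con} gives $6(aH)^2=\cW_*(\gamma_*)+O(\ve)$. Hence \eqref{boot} holds on the maximal interval $[t_0,T_*)$ of the normalized solution.

Suppose that $T_*<\infty$. Then $E_N$ and $\|I\|_{H^N(\T^3\times\Sp^2)}$ are bounded. Assume inductively that these norms are bounded at order $k-1\ge N$. Elliptic regularity in \eqref{lapse}--\eqref{shift} gives
\[
\|\alpha\|_{k+2}+\|X\|_{k+2}\le C_k(1+E_k+\|I\|_{H^k}),
\]
where $C_k$ may depend on the solution and on $T_*$. The energy identity of Lemma \ref{top} at order $k$, and the ordinary $H^k$ estimate for \eqref{eI}, then give a linear Gronwall inequality for $1+E_k+\|I\|_{H^k}$. So all Sobolev norms are bounded. The function $f$ is transported by the resulting smooth flow, and by \eqref{drift} its support stays in a compact subset of $\{\xi\ne0\}$. The equations bound all time derivatives. The solution therefore extends smoothly to normalized data at $T_*$, and Lemma \ref{eqs} continues it. This contradiction shows that $T_*=\infty$.

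Consider a future directed causal geodesic with affine parameter $s$, whose tangent has squared length $-m^2$. As a function of $t$, it follows the Hamiltonian $\alpha W-X\cdot\xi$, where $W=(m^2a^2+|\xi|_g^2)^{1/2}$. Moreover $ds/dt=a^2\alpha/W$. Hamilton's equations give
\[
|(\log W)'|\le H+C(|\p_tg|+|\p_xg|+|\p_x\alpha|+|\p_xX|)\le2H .
\]
So the geodesic exists for all later $t$, and $W/a^2$ is nonincreasing. Hence $s\to\infty$, which proves completeness. Every point in the future of the initial slice lies on a timelike geodesic issuing from it. The solution is therefore the whole future development. Estimate \eqref{drift} is Lemma \ref{mom}.
\end{proof}

\begin{proof}[Proof of $(A_2)$]
By \eqref{low}, $\fm_t$ converges weakly to a measure $\fm_\infty$, at the rate $t^{-1/20}$ on $C^1$ test functions. On such functions $\fm_\infty$ differs from $2P_{=0}I(t_0)\,d\omega$ by $O(\ve^2)$. So it satisfies \eqref{nondeg}, and $\gamma_\infty:=\gamma_{\fm_\infty}$ is within $O(\ve)$ of $\gamma_*$.

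By Lemma \ref{aux}, the curve $(\hat\gamma,\Lambda)$ stays within $O(\ve)$ of $(\gamma_\infty,0)$. It solves \eqref{ode} with $\fm=\fm_\infty$ up to errors $O(t^{-1/20})$. Since $\tau\sim\log(t/t_0)$, these errors decay exponentially in $\tau$. By Lemma \ref{hom} the linearization is uniformly exponentially stable. For small $\ve_0$, Duhamel's formula therefore gives
\[
|\hat\gamma-\gamma_\infty|+|\Lambda|\ls(t/t_0)^{-\kappa_0}
\]
with some $\kappa_0=\kappa_0(L)\in(0,1/20]$. Put $c_\infty=(\cW_{\fm_\infty}(\gamma_\infty)/6)^{1/2}$. Then \eqref{asym} follows from Lemma \ref{zero}, \eqref{ell} and \eqref{low}. Estimate \eqref{mix} follows from \eqref{Mint}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\begin{proof}
For the translation invariant solution, $f=\bar f$ at all times, and $(\gamma,a\Sigma)$ solves \eqref{ode} with a fixed measure satisfying \eqref{nondeg}. By Lemma \ref{hom}, this solution is global to the future, and $(\gamma,a\Sigma)\to(\bar\gamma_*,0)$. Also $a\to\infty$, because $d\log a/d\tau=\mathcal H$ has a positive lower bound. Choose $L$ so that the first two inequalities in \eqref{data} are strict for $\bar f$, and let $\ve\le\ve_0(L)$. On a sufficiently late slice $\mathcal S$, all four inequalities in \eqref{data} are strict.

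By Cauchy stability, the development of nearby data contains a compact slab reaching beyond $\mathcal S$, on which it is as close as we wish to the homogeneous solution in any prescribed $C^k$ norm. As in Lemma \ref{eqs}, the implicit function theorem gives a Cauchy surface of constant mean curvature near $\mathcal S$, with harmonic coordinates near the given ones. The induced normalized data are close to those on $\mathcal S$. By Lemma \ref{hom}, $\gamma_*$ depends continuously on $I$. So if the neighbourhood is small enough, these data satisfy \eqref{data} and
\[
|\gamma_*-\bar\gamma_*|+\|f(t_0)-\bar f\|_{L^\infty}\le\ve .
\]
Every inextendible causal geodesic meets this Cauchy surface, so Theorem \ref{thm1} gives $(B_1)$. It also gives $(A_1)$, $(A_2)$ and the bound on $g$ in $(B_2)$. Finally, $f$ is constant along null geodesics. By \eqref{drift}, $\bar f(\xi(t))$ varies along them by $O(t_0^{-1/2})$, with a constant depending only on $\bar f$. This gives the bound on $f$.
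\end{proof}

\end{document}
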